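\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\KL}[2]{D_{\mathrm{KL}}(#1\,\Vert\,#2)}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\title{Optimal mixing for independent sets of a given size\\ on graphs of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
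We study the down-up walk on the independent sets of size $k$ in an $n$-vertex graph of maximum degree $\Delta\ge3$. Let $\alpha_c(\Delta)$ be the density above which sampling such sets is NP-hard. We prove the following bounds, in which all implied constants are absolute:
\begin{itemize}
\item if $k\le(1-\delta)\alpha_c(\Delta)n$, the modified log-Sobolev constant is $\Omega(\delta^{O(1)}/k)$ and the mixing time is $O(\delta^{-O(1)}k\log k)$;
\item for every $k\le\alpha_c(\Delta)n$, the threshold included, the mixing time is $k^{O(1)}$.
\end{itemize}
Earlier analyses that approach $\alpha_c(\Delta)$ need both $\Delta$ and $\delta$ to be fixed. Our method also gives $O(k\log k)$ mixing up to the spectral threshold of Alev and Lau, on triangle-free graphs of large degree up to density $(1-\delta)/(\Delta+1)$, and for $k$ hard disks up to packing density $0.22$. The proof shows that product domination, which Chen, Feng, Yin and Zhang derived from spectral independence and marginal stability, survives conditioning on the size of the set.
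\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $\Delta$, where $\Delta\ge3$. For $S\subseteq V$, let $N[S]$ consist of $S$ and its neighbors. The \emph{hardcore model} with fugacities $\lambda_v>0$ is the distribution on independent sets of $G$ given by
\[
\mu(I)\propto\prod_{v\in I}\lambda_v .
\]
When all fugacities are equal, conditioning on $|I|=k$ gives the uniform distribution $\pi=\pi_{G,k}$ on independent sets of size $k$. This is the \emph{slice}, or canonical ensemble, of the hardcore model.

The standard Markov chain for $\pi$ is the \emph{down-up walk}. From the state $I$ it removes a uniformly random $u\in I$, and then inserts a vertex in one of two ways:
\begin{itemize}
\item (\emph{heat-bath}) insert a uniformly random vertex of $V\setminus N[I-u]$;
\item (\emph{Metropolis}) pick $v\in V$ uniformly, insert $v$ if $v\notin N[I-u]$, and otherwise put $u$ back.
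\end{itemize}
Both versions are reversible with respect to $\pi$, and our results hold for both. Writing $P$ for the transition matrix, the \emph{mixing time} and the \emph{modified log-Sobolev (MLS) constant} are
\[
\Tmix(\eps)=\max_I\min\{t: d_{\mathrm{TV}}(P^t(I,\cdot),\pi)\le\eps\},
\qquad
\rho^{\mathrm{DU}}=\inf_{f}\frac{\E_\pi[(f-Pf)\log f]}{\Ent_\pi[f]} .
\]
Here $0<\eps<1$, the infimum is over nonconstant $f>0$, and $\Ent_\pi[f]=\E_\pi[f\log f]-\E_\pi[f]\log\E_\pi[f]$.

Davies and Perkins \cite{DP23} located the computational threshold for sampling from $\pi$ at the density
\[
\alpha_c(\Delta)=\frac{\lambda_c}{1+(\Delta+1)\lambda_c},
\qquad\text{where}\quad
\lambda_c=\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}} .
\]
Sampling is possible in polynomial time at densities below $\alpha_c(\Delta)$, and impossible above it unless $\mathrm{NP}=\mathrm{RP}$. They conjectured that the down-up walk mixes rapidly below the threshold. Jain, Michelen, Pham and Vuong \cite{JMPV23} proved this for bounded degree, with mixing time $O_{\Delta,\delta}(k\log n)$ for $k\le(1-\delta)\alpha_c(\Delta)n$.

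Two cases have remained open. When $\Delta$ grows with $n$, the threshold is $\alpha_c(\Delta)\approx0.731/\Delta$, but to our knowledge polynomial mixing on all graphs was known only up to density about $0.5/\Delta$ \cite{BD97,AL20}. At the threshold itself we know of no polynomial bound, even for $\Delta=3$.

\subsection{Results for independent sets of a given size}
Our main theorem settles both cases.

\begin{theorem}[main theorem: all graphs]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\delta\in[0,1)$, let $G$ be an $n$-vertex graph of maximum degree at most $\Delta\ge3$, and let $1\le k\le(1-\delta)\alpha_c(\Delta)n$. Put $\Lambda=C\min\{1/\delta,k\}^{C}$. Then the down-up walk satisfies
\begin{equation}\label{eq:main}
\rho^{\mathrm{DU}}\ge\frac1{\Lambda k}
\qquad\text{and}\qquad
\Tmix(\eps)\le\Lambda k\log\frac{2k}{\eps}.
\end{equation}
\end{theorem}

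The bounds involve neither $n$ nor $\Delta$. Together with the hardness result of \cite{DP23}, they show that the walk mixes in polynomial time at every density at which any polynomial-time sampler can exist for all graphs, unless $\mathrm{NP}=\mathrm{RP}$. The constant $C$ given by the proof is very large, and we have not tried to reduce it.

\begin{remark}[optimality]
For fixed $\delta>0$ the order of the MLS bound is optimal on every graph. Indeed, the indicator of the least likely vertex shows that the spectral gap is $O(1/k)$, and the MLS constant is at most twice the gap. The order $k\log k$ is optimal whenever $n\ge k^{1+\Omega(1)}$. In that case, for small $c>0$, about $k^{1-c}$ of the initial vertices are untouched after $ck\log k$ steps, whereas a sample from $\pi$ contains only $O(k^2/n)$ of them in expectation (Lemma~\ref{lem:stable}).
\end{remark}

Our method applies whenever the hardcore model is spectrally independent at a suitable fugacity. We use spectral independence \cite{ALO20} in covariance form, and require it under external fields as in \cite{CFYZ21,CFYZ22}. Let $X_v$ be the indicator of $v\in I$.

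\begin{definition}[complete spectral independence]
Let $\eta\ge1$. A graph $G$ is \emph{$\eta$-completely spectrally independent at $\lambda$} if every hardcore model on an induced subgraph of $G$, with fugacities in $(0,(1+1/\eta)\lambda]$, satisfies
\[
\Var\Big[\sum_vc_vX_v\Big]\le\eta\sum_v c_v^2\,\E[X_v]\qquad\text{for all real }(c_v).
\]
\end{definition}

\begin{theorem}[from the hardcore model to its slices]\label{thm:transfer}
Let $\delta\in(0,1)$ and $1\le k\le(1-\delta)n/(\Delta+1)$. Suppose that for some $\lambda>0$:
\begin{enumerate}
\item on every induced subgraph $H$, the hardcore model at fugacity $\lambda$ has $\E|I|\ge\frac kn|V(H)|$;
\item $G$ is $\eta$-completely spectrally independent at $\lambda$.
\end{enumerate}
Then \eqref{eq:main} holds with $\Lambda$ depending only on $\delta$ and $\eta$.
\end{theorem}

\begin{corollary}[special graph classes]\label{cor:classes}
Let $\delta\in(0,1)$. In each of the following cases, \eqref{eq:main} holds with $\Lambda$ depending only on $\delta$:
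\begin{enumerate}
\item all adjacency eigenvalues of $G$ are at least $-\ell$, where $\ell\ge1$, and $k\le(1-\delta)n/(\Delta+\ell)$;
\item $G$ is triangle-free, $\Delta\ge\Delta_0(\delta)$, and $k\le(1-\delta)n/(\Delta+1)$.
\end{enumerate}
\end{corollary}

In the first range, Alev and Lau \cite{AL20} proved a spectral gap of $1/k^2$. The second range matches the computational threshold $(1+o(1))/\Delta$ for triangle-free graphs \cite{DP23}.

Bounds that are free of $n$ and $\Delta$ pass to continuum limits. Consider $k$ points in the unit torus $\mathbb T^d$ with pairwise distances greater than $2r$, where $r<1/4$. They are the centers of $k$ \emph{hard spheres}, and their packing density is $k\operatorname{vol}(B_r)$. The \emph{single-sphere chain} moves a uniformly random sphere to a uniformly random location, and rejects the move if it creates an overlap. It is the global-move version of the algorithm of Metropolis et al.\ \cite{MRR53}. Define
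\[
\beta_d=-\min_{\xi\in\mathbb R^d}\frac1{\operatorname{vol}(B_1)}\int_{B_1}\cos\langle\xi,x\rangle\,\mathrm dx .
\]

\begin{corollary}[hard spheres]\label{cor:spheres}
If the packing density is at most $(1-\delta)2^{-d}/(1+\beta_d)$, then from every initial configuration the single-sphere chain is within total variation distance $\eps$ of the uniform distribution on unordered configurations after $O_\delta(k\log(2k/\eps))$ steps.
\end{corollary}

In the plane, $\beta_2=-\min_{x>0}2J_1(x)/x<0.133$, so the corollary covers density $0.22$. Mixing in $O(k\log k)$ steps was previously proved below density $2^{-d-1}$ by Kannan, Mahoney and Montenegro \cite{KMM03}, and up to $0.154$ in the plane by Hayes and Moore \cite{HM14}.

\subsection{Results for general distributions}
Let $\pi$ be a distribution on subsets of a finite set $V$, with marginals $y_v=\E_\pi[X_v]>0$. We use the following Poisson form of the product domination property of Chen, Feng, Yin and Zhang \cite{CFYZ22}.

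\begin{definition}[product domination]
The distribution $\pi$ is \emph{$(1/\alpha)$-product dominated} if
\[
\log\E_\pi\prod_vz_v^{\alpha X_v}\le\alpha\sum_vy_v(z_v-1)\qquad\text{for all }z\in(0,\infty)^V .
\]
\end{definition}

The key idea of \cite{CFYZ22} is to prove such an inequality in two ranges: spectral independence handles bounded fields $z$, and marginal stability handles large ones. A slice need not be spectrally independent under all bounded fields, because a field that suppresses most vertices forces the $k$ particles into a small subgraph. We show that it is enough to have spectral independence \emph{before} conditioning.

For $a\in\mathbb R^V$, let $\mu_a(I)\propto\mu(I)\exp(\sum_{v\in I}a_v)$.

\begin{condition}\label{cond:general}
Let $\eta,R,K\ge1$. We have $\pi=\mu(\,\cdot\mid\mathcal A)$ for a distribution $\mu$ on $2^V$ and an event $\mathcal A$, and:
\begin{enumerate}
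\item (spectral independence) $\Var_{\mu_a}[\sum_vc_vX_v]\le\eta\sum_vy_vc_v^2$ for all $c$, whenever $\|a\|_\infty\le1/\eta$;
\item (stability of the event) $\mu_a(\mathcal A)\le R\,\mu(\mathcal A)$ whenever $\|a\|_\infty\le1/\eta$;
\item (marginal stability) $\pi(U\subseteq I)\le\prod_{v\in U}(Ky_v)$ for all $U\subseteq V$.
\end{enumerate}
\end{condition}

\begin{theorem}[main theorem: general]\label{thm:general}
Under Condition~\ref{cond:general}, $\pi$ is $(C\eta)$-product dominated, where $C$ depends only on $K$ and $R$.
\end{theorem}

The bound does not depend on how small $\mu(\mathcal A)$ is. It is also linear in $\eta$, which is what yields a polynomial bound at the threshold in Theorem~\ref{thm:main}.

\subsection{Background and related work}
For the Glauber dynamics of the hardcore model, spectral independence gave polynomial mixing for $\lambda<\lambda_c$ \cite{ALO20,CLV20} and then optimal mixing for bounded degree \cite{CLV21}. The degree restriction was removed in \cite{CFYZ22,CE22}, building on field dynamics \cite{CFYZ21} and entropic independence \cite{AJK22}. Chen, Chen, Yin and Zhang \cite{CCYZ25} proved polynomial mixing at $\lambda=\lambda_c$ by integrating an $O(1/\delta)$ bound along a localization process, and we use the same device. These results, like the recent log-Sobolev criterion of Miao and Yin \cite{MY26}, concern chains that change the number of particles.

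The closest work on slices is \cite{JMPV23}. It transfers influence bounds from the hardcore model to the slice through zero-freeness and an Edgeworth expansion, in the spirit of the local central limit theorem of \cite{JPSS22}. Jain, Pham and Vuong \cite{JPV26} later obtained entropy conservation on the slice from independence under sparse pinnings. The constants in both papers depend on $\Delta$. We follow \cite{DP23,JMPV23} in comparing the slice with the hardcore model of the same mean size. However, we only need to estimate $\mu(|I|=k)$ up to a constant factor, and we do so by elementary identities.

The covariance bound behind Corollary~\ref{cor:classes}(1) is due to Chen, Chen, Chen, Yin and Zhang \cite{CCC25}. We give the Bochner-type proof of \cite{GJM26a}, whose method goes back to \cite{BCDP06}. For hard spheres, birth-and-death dynamics has recently been analyzed in \cite{KVZ26,GJM26b}. Corollary~\ref{cor:spheres} concerns the classical chain with a fixed number of spheres, and we do not claim that it gives the best density for sampling by arbitrary algorithms.

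\section{Outline of Proofs}\label{sec:outline}

Throughout, $D=\Delta+1$. Since $(1+1/x)^{x+1}$ decreases from $4$ to $\e$ on $[1,\infty)$,
\begin{equation}\label{eq:lc}
\lambda_c\le4,\qquad \Delta\lambda_c\le12,\qquad \e<D\lambda_c\le16 .
\end{equation}
For $k\ge1$ and $n>kD$, put
\[
b=b(G,k)=\frac k{n-kD},\qquad\text{so that}\qquad n-kD=\frac n{1+bD}.
\]
For $B\ge1$, we call the pair $(G,k)$ \emph{$B$-dilute} if $n>kD$ and $bD\le B$. The \emph{matching fugacity} $\lambda(G,k)$ is the common fugacity at which $\E|I|=k$. It exists and is at most $b$ (Section~\ref{sec:prelim-hc}).

\subsection{Product domination and entropic independence of slices}
Let $\varphi(p,q)=p\log(p/q)-p+q\ge0$. For a distribution $\nu$ on subsets, write $\nu_v=\E_\nu[X_v]$.

\begin{definition}[entropic independence \cite{AJK22}]
A distribution $\pi$ with marginals $y_v$ is \emph{$\eta$-entropically independent} if $\sum_v\varphi(\nu_v,y_v)\le\eta\,\KL{\nu}{\pi}$ for every $\nu$ supported within the support of $\pi$.
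\end{definition}

An $\eta$-product dominated distribution is $\eta$-entropically independent (Section~\ref{sec:prelim-ent}). Applying Theorem~\ref{thm:general} to the event $\{|I|=k\}$ gives the following lemma, proved in Section~\ref{sec:slice}.

\begin{lemma}\label{lem:slice}
Let $(G,k)$ be $B$-dilute and let $\lambda=\lambda(G,k)$. Suppose that $G$ is $\eta$-completely spectrally independent at $\lambda$, and that $\Var|I|\le\sigma^2k$ at fugacity $\lambda$. Then $\pi_{G,k}$ is $(C\eta)$-entropically independent, where $C\ge1$ depends only on $B$ and $\sigma$.
\end{lemma}

One can always take $\sigma^2=\eta$. For Theorem~\ref{thm:main} this is too lossy, since $\eta$ diverges at $\lambda_c$. The following lemma, which is known \cite{CLV20,CFYZ21}, gives the rate of divergence.

\begin{lemma}\label{lem:influence}
Let $0<\delta<1$. A hardcore model on a graph of maximum degree at most $\Delta$, with all fugacities at most $(1-\delta)\lambda_c$, satisfies $\sum_u|\Cov(X_v,X_u)|\le\frac{121}\delta\Var[X_v]$ for every $v$.
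\end{lemma}

The next lemma shows that the variance of the size nevertheless stays of order $k$ all the way to the threshold. The reason is that a density at most $\alpha_c(\Delta)$ forces a nearly critical model to behave like a union of cliques. Both lemmas are proved in Section~\ref{sec:app}.

\begin{lemma}\label{lem:variance}
If $n>kD$ and $b(G,k)<\lambda_c$, then $\Var|I|\le2500k$ at the matching fugacity.
\end{lemma}

\subsection{Links and boosting}
Let $S$ be an independent set of size $k-j$. Conditioning $\pi_{G,k}$ on $S\subseteq I$ leaves $\pi_{G_S,j}$, where $G_S=G-N[S]$. We call $(G_S,j)$ a \emph{$j$-link}. Since $|V(G_S)|\ge n-(k-j)D$,
\begin{equation}\label{eq:link}
b(G_S,j)\le\frac jk\,b(G,k)\qquad\text{and}\qquad\frac j{|V(G_S)|}\le\frac kn .
\end{equation}
Passing to links therefore lowers the fugacity, just as field dynamics does in \cite{CFYZ21,CFYZ22}.

We say that $P$ \emph{contracts entropy at rate $\rho$} if $\KL{\nu P}{\pi}\le(1-\rho)\KL{\nu}{\pi}$ for all $\nu$.

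\begin{lemma}[boosting]\label{lem:boost}
Let $(G,k)$ be $B$-dilute. Suppose that for $2\le j<k$ every $j$-link is $\eta_j$-entropically independent, where $\eta_j\ge1$. Then, for some $C$ depending only on $B$, the heat-bath walk contracts entropy at rate
\[
\frac1k\exp\Big(-C-\frac Ck\sum_{j=2}^{k-1}\eta_j\Big).
\]
\end{lemma}

The usual local-to-global bound \cite{AJK22} loses a factor of about $k^{\eta-1}$. We avoid this loss in Section~\ref{sec:boost} by proving that small links are $(1+O(j/k))$-entropically independent. The last ingredient is proved in Appendix~\ref{sec:mix}.

\begin{lemma}\label{lem:mix}
If $(G,k)$ is $B$-dilute and the heat-bath walk contracts entropy at rate $1/(\Lambda_0k)$, where $\Lambda_0\ge1$, then both versions of the walk satisfy \eqref{eq:main} with $\Lambda=C(B)\Lambda_0$.
\end{lemma}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
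The hypothesis gives $b(G,k)\le(1-\delta)\lambda_c$, so $(G,k)$ and all its links are $16$-dilute. By \eqref{eq:link}, a $j$-link with $j<k$ has $b\le(1-\delta_j)\lambda_c$, where
\[
\delta_j=1-(1-\delta)\frac jk\ge\max\Big\{\delta,\frac{k-j}k\Big\}>0 .
\]
Lemma~\ref{lem:influence} with gap $\delta_j/2$, together with $|c_uc_v|\le(c_u^2+c_v^2)/2$, shows that the link is $(242/\delta_j)$-completely spectrally independent at its matching fugacity. By Lemma~\ref{lem:variance} we may take $\sigma=50$ in Lemma~\ref{lem:slice}. Hence $\eta_j=C'/\delta_j$ is admissible for an absolute constant $C'$, and
\[
\frac1k\sum_{j=2}^{k-1}\eta_j\le C'\sum_{i=1}^{k-1}\frac1{\max\{\delta k,i\}}\le C'\big(2+\log\min\{1/\delta,k\}\big).
\]
Lemmas~\ref{lem:boost} and~\ref{lem:mix} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The pair $(G,k)$ and its links are $(1/\delta)$-dilute. By \eqref{eq:link} and the first hypothesis, every link has matching fugacity at most $\lambda$. Lemma~\ref{lem:slice} with $\sigma^2=\eta$ then bounds every $\eta_j$ in terms of $\delta$ and $\eta$. Apply Lemmas~\ref{lem:boost} and~\ref{lem:mix}.
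\end{proof}

\subsection{Open problems}
Our proof gives a very large exponent at $k=\lfloor\alpha_c(\Delta)n\rfloor$, and the true worst-case exponent is unknown to us. The proof also needs a constant fraction of the vertices to remain available in every link, which restricts it to $k<n/(\Delta+1)$. For hard spheres this is packing density $2^{-d}$. It would be interesting to prove optimal mixing beyond that density from a suitable initial state.

\section{Preliminaries}

\subsection{Entropy and coupling}\label{sec:prelim-ent}
For any $h\ge0$ that is positive on the support of $\nu$, the Gibbs variational inequality states that
\begin{equation}\label{eq:gibbs}
\KL\nu\pi\ge\E_\nu[\log h]-\log\E_\pi[h].
\end{equation}
Take $h=\prod_vz_v^{\alpha X_v}$ with $z_v=\nu_v/y_v$, passing to a limit where $\nu_v=0$. This shows that $(1/\alpha)$-product domination implies $(1/\alpha)$-entropic independence.

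If $\pi$ is supported on sets of size $k$, then $\frac1k\sum_v\varphi(\nu_v,y_v)$ is the relative entropy between the laws of a uniformly random element of $I$ under $\nu$ and under $\pi$. By data processing, such a $\pi$ is always $k$-entropically independent.

We use the following standard consequence of path coupling \cite{BD97}; see \cite[Theorems~13.1 and~14.6]{LP17}.

\begin{lemma}\label{lem:coupling}
Let $Q$ be a Markov kernel on $V^k$ and let $\gamma>0$. Suppose that any two tuples at Hamming distance one have a one-step coupling with expected Hamming distance at most $1-\gamma$. If $Q$ is reversible with respect to a distribution $m$, then $\gamma\Var_m[f]\le\E_m[f(f-Qf)]$ for all $f$.
\end{lemma}

\subsection{The hardcore model}\label{sec:prelim-hc}
A vertex is \emph{free} for $I$ if it lies outside $N[I]$. Since $\mu(I+v)=\lambda_v\mu(I)$ for free $v$, we have the discrete Georgii--Nguyen--Zessin identity
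\begin{equation}\label{eq:gnz}
\E\sum_{v\in I}h(I,v)=\E\sum_{v\text{ free}}\lambda_v\,h(I+v,v).
\end{equation}
In particular $\E[X_v]\le\lambda_v$. At least $n-D|I|$ vertices are free, so at a common fugacity $\lambda$ we get $\E|I|\ge\lambda(n-D\,\E|I|)$. This is the known occupancy bound used in \cite{DP23}:
\begin{equation}\label{eq:occupancy}
\E|I|\ge\frac{\lambda n}{1+\lambda D}.
\end{equation}
The right side equals $k$ at $\lambda=b(G,k)$. Since $\E|I|$ increases continuously from $0$, the matching fugacity exists and is at most $b$.

\subsection{Marginal stability of slices}
\begin{lemma}\label{lem:stable}
Let $n>kD$, and let $y_v$ be the marginals of $\pi=\pi_{G,k}$. Then $\pi(U\subseteq I)\le b^{|U|}$ for all $U\subseteq V$, and $y_v\ge\e^{-bD}k/n$. In particular, if $(G,k)$ is $B$-dilute and $K=(1+B)\e^B$, then $b\le Ky_v$ and Condition~\ref{cond:general}(3) holds.
\end{lemma}

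\begin{proof}
Let $i_j(H)$ count the independent $j$-sets of an induced subgraph $H$. Counting one-vertex extensions gives
\[
\big(|V(H)|-(j-1)D\big)\,i_{j-1}(H)\le j\,i_j(H)\le|V(H)|\,i_{j-1}(H).
\]
Hence $\pi(U\subseteq I)\le i_{k-|U|}(G)/i_k(G)\le b^{|U|}$ when $|U|\le k$, and the probability is zero otherwise. Also
\[
y_v=\frac{i_{k-1}(G-N[v])}{i_k(G)}\ge\frac kn\cdot\frac{i_{k-1}(G-N[v])}{i_{k-1}(G)} .
\]
The last ratio is $1$ if $k=1$. For $k\ge2$, delete the vertices of $N[v]$ one at a time. If $H-w$ has at least $n-D$ vertices, then
\[
i_{k-1}(H)\le i_{k-1}(H-w)+i_{k-2}(H-w)\le(1+b)\,i_{k-1}(H-w).
\]
So the ratio is at least $(1+b)^{-D}\ge\e^{-bD}$. Finally, $b=(1+bD)k/n$.
\end{proof}

By expanding the product, Condition~\ref{cond:general}(3) gives
\begin{equation}\label{eq:large}
\E_\pi\prod_v(1+w_vX_v)\le\exp\Big(K\sum_vy_vw_v\Big)\qquad\text{for all }w\ge0 .
\end{equation}

\section{Product Domination under Conditioning}

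This section proves Theorem~\ref{thm:general}. Write $\|a\|_y^2=\sum_vy_va_v^2$ and $F_a=\sum_va_v(X_v-y_v)$.

\subsection{Small fields}
Conditioning on $\mathcal A$ costs an additive constant in the logarithm of the moment generating function. We remove this constant by using marginal stability.

\begin{lemma}\label{lem:small}
Under Condition~\ref{cond:general}, there is $C_1=C_1(K,R)\ge1$ such that
\[
\log\E_\pi[\e^{F_a}]\le C_1\eta\|a\|_y^2\qquad\text{whenever }\|a\|_\infty\le\frac1{2\eta}.
\]
\end{lemma}

\begin{proof}
Let $x$ be the vector of marginals of $\mu$, and first let $\|a\|_\infty\le1/\eta$. The second derivative of $t\mapsto\log\E_\mu[\e^{t\langle a,X\rangle}]$ is $\Var_{\mu_{ta}}[\langle a,X\rangle]$. So the first two parts of the condition give
\[
\E_\pi[\e^{\langle a,X\rangle}]=\E_\mu[\e^{\langle a,X\rangle}]\,\frac{\mu_a(\mathcal A)}{\mu(\mathcal A)}\le R\exp\Big(\langle a,x\rangle+\frac\eta2\|a\|_y^2\Big).
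\]
Applying this to $-a$ and using Jensen's inequality gives $\langle a,x-y\rangle\le\log R+\frac\eta2\|a\|_y^2$. Therefore
\begin{equation}\label{eq:defect}
\E_\pi[\e^{F_a}]\le R^2\exp(\eta\|a\|_y^2)\qquad\text{whenever }\|a\|_\infty\le1/\eta .
\end{equation}

Now let $0<\|a\|_\infty\le1/(2\eta)$ and put $s=\sqrt\eta\,\|a\|_y$. If $s\ge1/2$, then \eqref{eq:defect} gives $\log\E_\pi[\e^{F_a}]\le(1+8\log R)s^2$. Assume that $s<1/2$. Write $a=a'+a''$, where $a'$ keeps the coordinates with $|a_v|\le s/\eta$ and $a''$ keeps the others. By Cauchy--Schwarz, it suffices to bound $\log\E_\pi[\e^{2F_{a'}}]$ and $\log\E_\pi[\e^{2F_{a''}}]$ by $O_{K,R}(s^2)$.

The vectors $\pm a'/s$ satisfy the hypothesis of \eqref{eq:defect}. Hence $Y=F_{a'}/s$ has mean zero and $\E_\pi[\e^{\pm Y}]\le\e R^2$. For $0\le\tau\le1$, the power series gives $\e^{\tau Y}\le1+\tau Y+\tau^2(\e^Y+\e^{-Y})$. Taking $\tau=2s$ yields
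\[
\log\E_\pi[\e^{2F_{a'}}]\le8\e R^2s^2 .
\]

For the other part, put $w_v=\e^{2a''_v}-1$. Since $|2a''_v|\le1$, we have $|w_v|\le4|a''_v|$ and $w_v-2a_v''\le4(a_v'')^2$. Every nonzero coordinate of $a''$ exceeds $s/\eta$ in absolute value, so
\[
\sum_vy_v|w_v|\le\frac{4\eta}s\|a\|_y^2=4s\le2 .
\]
Expand the product below, keep the linear terms, and bound the rest by marginal stability:
\[
\E_\pi\prod_v(1+w_vX_v)\le1+\sum_vy_vw_v+\sum_{i\ge2}\frac{(4Ks)^i}{i!}\le1+\sum_vy_vw_v+16K^2\e^{2K}s^2 .
\]
It follows that
\[
\log\E_\pi[\e^{2F_{a''}}]\le\sum_vy_v(w_v-2a''_v)+16K^2\e^{2K}s^2\le(4+16K^2\e^{2K})s^2 .\qedhere
\]
\end{proof}

\subsection{Extension to all fields (proof of Theorem~\ref{thm:general})}
Choose $T=T(K)\ge4$ so that $K\sqrt t\log t\le t-1$ for all $t\ge T$. Put $\alpha=1/(9C_1T\eta)$. Given $z\in(0,\infty)^V$, let $V_1=\{v:z_v\le T\}$ and $V_2=V\setminus V_1$. By Cauchy--Schwarz, it suffices to prove that
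\begin{equation}\label{eq:halves}
\log\E_\pi\prod_{v\in V_i}z_v^{2\alpha X_v}\le2\alpha\sum_{v\in V_i}y_v(z_v-1)\qquad\text{for }i=1,2 .
\end{equation}

For $0<t\le T$ we have $t-1-\log t\ge(t-1)^2/(2T)$. Set $a_v=0$ on $V_2$, and on $V_1$ set
\[
a_v=2\alpha\Big(z_v-1-\frac{(z_v-1)^2}{2T}\Big)\ge2\alpha\log z_v .
\]
Then $|a_v|\le3\alpha|z_v-1|\le1/(2\eta)$ on $V_1$. By Lemma~\ref{lem:small}, the left side of \eqref{eq:halves} for $i=1$ is at most
\[
\langle a,y\rangle+C_1\eta\|a\|_y^2\le2\alpha\sum_{v\in V_1}y_v(z_v-1)+\Big(9C_1\eta\alpha^2-\frac\alpha T\Big)\sum_{v\in V_1}y_v(z_v-1)^2 .
\]
The last coefficient is zero by the choice of $\alpha$.

On $V_2$ we have $K(z_v^{2\alpha}-1)\le2\alpha Kz_v^{2\alpha}\log z_v\le2\alpha(z_v-1)$, because $2\alpha\le1/2$. So \eqref{eq:halves} for $i=2$ follows from \eqref{eq:large}. \qed

\section{Stability of the Size Constraint}\label{sec:slice}

In this section we verify Condition~\ref{cond:general} for the event $\{|I|=k\}$ and prove Lemma~\ref{lem:slice}. For a hardcore model $\mu$, define
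\[
P_j=\mu(|I|=j),\qquad\Phi(I)=\sum_{v\text{ free}}\lambda_v,\qquad r_j=\E[\Phi\mid|I|=j].
\]

\subsection{Smoothness of the size distribution}
\begin{lemma}\label{lem:smooth}
Suppose that $D\lambda_v\le u$ for all $v$. Then:
\begin{enumerate}
\item $\E[(\Phi-|I|)^2]\le(1+u)\E|I|$;
\item $kP_k\le\sqrt{(1+u)\E|I|}$ for every $k\ge1$;
\item if $P_{j+1}>0$, then $P_{j+1}/P_j=r_j/(j+1)$ and $r_{j+1}\ge r_j-u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a free vertex decreases $\Phi$ by at most $u$. Put $W=\Phi-|I|$. By \eqref{eq:gnz}, $\E[\Phi]=\E|I|$ and
\[
\E[|I|\,W]=\E\sum_{v\text{ free}}\lambda_vW(I+v)\ge\E[\Phi\cdot(W-1-u)].
\]
Rearranging proves (1).

Identity \eqref{eq:gnz} also gives $(j+1)P_{j+1}=\E[\Phi;\,|I|=j]=r_jP_j$. Thus $(j+1)P_{j+1}-jP_j=\E[W;\,|I|=j]$. Summing over $j<k$ gives $kP_k\le\E|W|$, and (2) follows from (1).

Finally, \eqref{eq:gnz} and Jensen's inequality give
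\[
(j+1)P_{j+1}r_{j+1}=\E\Big[\sum_{v\text{ free}}\lambda_v\Phi(I+v);\,|I|=j\Big]\ge\E[\Phi(\Phi-u);\,|I|=j]\ge P_jr_j(r_j-u).
\]
Dividing by $(j+1)P_{j+1}=r_jP_j$ proves (3).
\end{proof}

\subsection{A lower bound at the mean}
Chebyshev's inequality shows that some size near $k$ has probability $\Omega(k^{-1/2})$. Lemma~\ref{lem:smooth}(3) carries this bound to $k$ itself.

\begin{lemma}\label{lem:lower}
Let $(G,k)$ be $B$-dilute, and suppose that $\Var|I|\le\sigma^2k$ at the matching fugacity. There are $k_0$ and $c>0$, depending only on $B$ and $\sigma$, such that $P_k\ge c/\sqrt k$ if $k\ge k_0$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:smooth} applies with $u=B$. Put $h=2\sqrt{(\sigma^2+1+B)k}$, and choose $k_0$ so that $(B+2)h\le k/2$ for $k\ge k_0$. By Jensen's inequality and Lemma~\ref{lem:smooth}(1), $\E[(r_{|I|}-|I|)^2]\le(1+B)k$. So with probability at least $1/2$, both $||I|-k|\le h$ and $|r_{|I|}-|I||\le h$. Hence there is a $j$ with
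\[
|j-k|\le h,\qquad|r_j-j|\le h,\qquad P_j\ge\frac1{6h}.
\]

Suppose that $j\le k$. For $j\le i<k$, Lemma~\ref{lem:smooth}(3) gives $r_i\ge r_j-B(i-j)\ge k-(B+2)h$. Therefore $P_{i+1}/P_i\ge1-(B+2)h/k$.

Suppose instead that $j>k$. For $k\le i<j$, it gives $r_i\le r_j+B(j-i)\le k+(B+2)h$. Therefore $P_i/P_{i+1}\ge(1+(B+2)h/k)^{-1}$.

In both cases $P_k\ge P_j\exp(-2(B+2)h^2/k)$, and $h^2/k$ depends only on $B$ and $\sigma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:slice}}
If $k<k_0$, use the trivial bound $k$ on entropic independence. Otherwise let $\mu$ be the hardcore model at $\lambda=\lambda(G,k)$, let $K=(1+B)\e^B$, and put $\eta'=2K\eta$. We verify Condition~\ref{cond:general} with parameter $\eta'$. Part (3) is Lemma~\ref{lem:stable}.

Let $\|a\|_\infty\le1/\eta'$. Then $\mu_a$ is a hardcore model with fugacities at most $(1+1/\eta)\lambda\le2b$. Its marginals are at most $2b\le2Ky_v$, so complete spectral independence gives part (1).

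Under $\mu_a$ we also have $\E|I|\le2bn\le2(1+B)k$. Lemma~\ref{lem:smooth}(2) with $u=2B$ gives
\[
\mu_a(|I|=k)\le\frac{2(1+B)}{\sqrt k}.
\]
By Lemma~\ref{lem:lower}, part (2) holds with $R=\max\{1,2(1+B)/c\}$. The lemma now follows from Theorem~\ref{thm:general}. \qed

\section{Entropy Contraction via Boosting}\label{sec:boost}

This section proves Lemma~\ref{lem:boost}. We need two further bounds on entropic independence: a nearly sharp one at low density, and a weak one that holds for every dilute pair. In both proofs, $m_v=y_v/k$ is the law of a uniformly random element of $I\sim\pi$.

\subsection{Entropic independence at low density}
\begin{lemma}\label{lem:dilute}
If $n>kD$ and $\theta=b(G,k)D\le1/100$, then $\pi_{G,k}$ is $(1+100\theta)$-entropically independent.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stable}, $\e^{-\theta}\le nm_v\le\e^\theta$. Also $kD\le\theta n$. For $z\ge0$, let $|z|=\sum_vz_v$, let $Z_j(z)$ be the sum of $\prod_{v\in I}z_v$ over independent $j$-sets $I$, and put
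\[
g(z)=\E_\pi\prod_{v\in I}z_v=\frac{Z_k(z)}{Z_k(\mathbf 1)},\qquad\Psi(z)=\sum_vm_v\varphi(z_v,1).
\]
We will show that
\begin{equation}\label{eq:dilute}
\log g(z)\le48\theta k\Psi(z)\qquad\text{whenever }\sum_vm_vz_v=1 .
\end{equation}
Applying \eqref{eq:gibbs} to $h=\prod_{v\in I}z_v$ with $z_v=\nu_v/y_v$ then gives $\KL\nu\pi\ge(1-48\theta)\sum_v\varphi(\nu_v,y_v)$, which proves the lemma.

\emph{Bounded fields.} Call $z$ \emph{flat} if $\sum_vm_vz_v=1$ and $0\le z_v\le4$ for all $v$. A flat $z$ has $|z|\ge\e^{-\theta}n$. So every closed neighborhood has $z$-weight at most $4D\le5\theta|z|/k$, and
\begin{equation}\label{eq:ext}
jZ_j(z)\ge(1-5\theta)\,|z|\,Z_{j-1}(z)\qquad\text{for }1\le j\le k .
\end{equation}
Let $z$ be flat and positive, and let $\pi^z(I)\propto\pi(I)\prod_{v\in I}z_v$. By \eqref{eq:ext}, its marginals satisfy $y_v^z\le z_vZ_{k-1}(z)/Z_k(z)\le2y_vz_v$.

Consider the chain on $V^k$ that resamples a uniformly random coordinate with probabilities proportional to $z$, avoiding the closed neighborhoods of the other coordinates. It is reversible with respect to the law of a randomly ordered sample from $\pi^z$. Changing one coordinate changes the resampling law of any other by at most $5\theta/((1-5\theta)k)\le6\theta/k$ in total variation. So Lemma~\ref{lem:coupling} applies with $\gamma=(1-6\theta)/k$. For the function $\sum_ic_{v_i}$ of the tuple $(v_1,\dots,v_k)$, it gives
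\begin{equation}\label{eq:dilute-si}
\Var_{\pi^z}\Big[\sum_vc_vX_v\Big]\le\frac1{1-6\theta}\sum_vy_v^zc_v^2\le(1+8\theta)\sum_vy_v^zc_v^2 .
\end{equation}

Now let $z$ be any flat field. For $0\le s<1$, the field $z(s)=\mathbf 1+s(z-\mathbf 1)$ is flat and positive. The function $\psi(s)=\log g(z(s))$ has $\psi(0)=\psi'(0)=0$. With $c_v=(z_v-1)/z_v(s)$, inequality \eqref{eq:dilute-si} gives
\[
\psi''(s)=\Var_{\pi^{z(s)}}\Big[\sum_vc_vX_v\Big]-\sum_vy_v^{z(s)}c_v^2\le16\theta\sum_vy_v\frac{(z_v-1)^2}{z_v(s)} .
\]
Since $\int_0^1(1-s)(z_v-1)^2/z_v(s)\,\mathrm ds=\varphi(z_v,1)$, we conclude that
\begin{equation}\label{eq:flat}
\log g(z)\le16\theta k\Psi(z)\qquad\text{for flat }z .
\end{equation}

\emph{Large fields.} Let $\sum_vm_vz_v=1$. Put $z''_v=(z_v-2)_+$ and $\omega=\sum_vm_vz''_v$. The tangent to $\varphi(\cdot,1)$ at $2$ has slope $\log2$, so $\omega\le2\Psi(z)$.

If $\omega\ge1/2$, use $Z_k(z)\le(\e^\theta n)^k/k!$ and $Z_k(\mathbf 1)\ge(n/(1+\theta))^k/k!$. These give $\log g(z)\le2\theta k\le8\theta k\Psi(z)$.

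If $\omega<1/2$, write $z=(1-\omega)z'+z''$, where $z'_v=\min\{z_v,2\}/(1-\omega)$ is flat. We have $|z''|\le\e^{2\theta}\omega|z'|$. Expand $Z_k(z)$, drop all constraints on the vertices weighted by $z''$, and apply \eqref{eq:ext}:
\[
Z_k(z)\le\sum_{j=0}^k\frac{|z''|^j}{j!}(1-\omega)^{k-j}Z_{k-j}(z')\le Z_k(z')\Big(1-\omega+\frac{\e^{2\theta}\omega}{1-5\theta}\Big)^k\le Z_k(z')\,\e^{8\theta\omega k}.
\]
Moreover, $\bar z_v=\min\{z_v,2\}$ satisfies $\sum_vm_v\bar z_v\log\bar z_v=\Psi(\bar z)-\omega\le\Psi(z)-\omega$. Hence
\[
\Psi(z')\le\frac{\Psi(z)-\omega}{1-\omega}-\log(1-\omega)\le\frac{\Psi(z)}{1-\omega}\le2\Psi(z).
\]
By \eqref{eq:flat}, $\log g(z)\le32\theta k\Psi(z)+8\theta\omega k\le48\theta k\Psi(z)$. This proves \eqref{eq:dilute}.
\end{proof}

\subsection{A bound for all dilute pairs}
\begin{lemma}\label{lem:weak}
For each $B\ge1$ there is $c\in(0,1/2]$ such that $\pi_{G,k}$ is $((1-c)k)$-entropically independent for every $B$-dilute pair with $k\ge2$.
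\end{lemma}

\begin{proof}
Let $K=(1+B)\e^B$ and $Q(v,w)=\pi(w\in I\mid v\in I)/(k-1)$ for $w\ne v$, with $Q(v,v)=0$. A uniformly random ordered pair of distinct elements of $I\sim\pi$ has law $m_vQ(v,w)$. Lemma~\ref{lem:stable}, applied to a link, gives $Q(v,w)\ge\e^{-B}/n$ for $w\notin N[v]$. Two closed neighborhoods miss at least $n-2D\ge n/(1+B)$ vertices. So any two rows of $Q$ are within total variation distance $1-1/K$, and Lemma~\ref{lem:coupling} for tuples of length one shows that $Q$ has spectral gap at least $1/K$.

Given $\nu$, put $f_v=\nu_v/y_v$, $H=\KL\nu\pi$ and $\Psi=\sum_vm_v\varphi(f_v,1)$. We must show that $\Psi\le(1-c)H$. Project to the ordered pair and apply \eqref{eq:gibbs} with $h(v,w)=\sqrt{f_vf_w}$:
\[
H\ge\Psi-\log\E_m[\sqrt f\,Q\sqrt f]\ge\Psi+\frac1K\Var_m[\sqrt f]\ge\Psi+\frac1{2K}\E_m[(\sqrt f-1)^2].
\]
Let $T=\e^{4K}$. For $t\le T$ we have $\varphi(t,1)\le(t-1)^2\le4T(\sqrt t-1)^2$. So the vertices with $f_v\le T$ contribute at most $8KT(H-\Psi)$ to $\Psi$.

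For the other vertices, apply \eqref{eq:gibbs} with $h=\prod_{v:f_v>T}f_v^{X_v}$ and use \eqref{eq:large}:
\[
H\ge\sum_{v:f_v>T}\nu_v(\log f_v-K)\ge\frac{3k}4\sum_{v:f_v>T}m_v\varphi(f_v,1).
\]
Since $k\ge2$, these vertices contribute at most $2H/3$. Thus $\Psi\le8KT(H-\Psi)+2H/3$, and we can take $c=1/(3+24KT)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:boost}}
We use the chain-rule argument of \cite{CGM19,AJK22}. Sample $I\sim\nu$ and reveal its elements in uniformly random order. When the revealed set $S$ has size $k-j$, let $\nu^S$ be the conditional law of the remaining elements, and put
\[
H_j=\E_S\big[\KL{\nu^S}{\pi_{G_S,j}}\big].
\]
Then $H_k=\KL\nu\pi$. By the chain rule, $H_j-H_{j-1}$ is the expected relative entropy of the next revealed element. So if all $j$-links are $\eta_j^*$-entropically independent, then $H_{j-1}\ge(1-\eta_j^*/j)H_j$.

The relative entropy remaining after the down step of the walk is $H_k-H_1$, and the up step cannot increase it. The heat-bath walk therefore contracts entropy at rate
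\[
\prod_{j=2}^k\Big(1-\frac{\eta_j^*}j\Big)=\frac1k\prod_{j=2}^k(1-x_j),\qquad\text{where }x_j=\frac{\eta_j^*-1}{j-1}.
\]
Let $\eta_j^*\ge1$ be the smallest of the bounds supplied by the hypothesis and by Lemmas~\ref{lem:dilute} and~\ref{lem:weak}. All links are $B$-dilute, so Lemma~\ref{lem:weak} gives $x_j\le1-c$. Hence $1-x_j\ge\e^{-x_j/c}$.

If $j\le k/(100B)$, then \eqref{eq:link} and Lemma~\ref{lem:dilute} give $\eta^*_j\le1+100Bj/k$, so $x_j\le200B/k$. If $k/(100B)<j<k$, then $x_j\le2\eta_j/j\le200B\eta_j/k$. Finally $x_k\le1$. Altogether,
\[
\sum_{j=2}^kx_j\le1+\frac{200B}k\sum_{j=2}^{k-1}\eta_j ,
\]
which proves the lemma. \qed

\section{Applications to Independent Sets and Hard Spheres}\label{sec:app}

\subsection{Verifying spectral independence (proof of Lemma~\ref{lem:influence})}
For completeness we give the short argument, which combines Weitz's recursion \cite{Wei06} with the potential of \cite{LLY13} as in \cite{CLV20}.

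Let $p$ be the marginal of $v$, let $R_v=p/(1-p)$, and put $S(G,v)=\sum_u|\partial\log R_v/\partial\log\lambda_u|$. Since $\Cov(X_v,X_u)=\partial p/\partial\log\lambda_u$, it suffices to prove that $S(G,v)\le121/\delta$.

List the neighbors of $v$ as $w_1,w_2,\dots$, and let $p_i$ be the marginal of $w_i$ in $G_i=G-v-w_1-\dots-w_{i-1}$. Then
\[
R_v=\lambda_v\prod_i(1-p_i),\qquad\text{and so}\qquad S(G,v)\le1+\sum_ip_iS(G_i,w_i).
\]
Each $w_i$ has degree at most $d=\Delta-1$ in $G_i$.

Suppose first that $v$ also has degree at most $d$, and put $\bar p=\frac1d\sum_ip_i$. By the AM--GM inequality, $R_v\le(1-\delta)\lambda_c(1-\bar p)^d$. The maximum of $(1-t)^d(d^2t-1)$ on $[0,1]$ is attained at $t=1/d$ and equals $1/\lambda_c$. Hence $(d^2\bar p-1)R_v\le1-\delta$. Using Cauchy--Schwarz and $R_v\le4$,
\[
\Big(\sum_i\sqrt{pp_i}\Big)^2\le\frac{d^2\bar pR_v}{1+R_v}\le1-\frac\delta{1+R_v}\le\Big(1-\frac\delta{10}\Big)^2 .
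\]
Since $p\le\lambda_c$, induction on the number of vertices gives $\sqrt p\,S(G,v)\le10\sqrt{\lambda_c}/\delta$ for every such $v$. For arbitrary $v$, one more step of the recursion gives $S(G,v)\le1+10\Delta\lambda_c/\delta\le121/\delta$, by \eqref{eq:lc}. \qed

\subsection{Variance of the size (proof of Lemma~\ref{lem:variance})}
Let $\lambda\le b<\lambda_c$ be the matching fugacity. Put $\gamma=1-\lambda/\lambda_c$ and $\eta=121/\gamma$. The number of free vertices is $n-D|I|+Y$, where
\[
Y=\sum_v(\Delta-\deg v)X_v+\sum_v\big(|I\cap N[v]|-1\big)_+\ge0 .
\]
Note that $Y$ vanishes identically on a disjoint union of copies of $K_{\Delta+1}$. We have $\Phi=\lambda(n-D|I|+Y)$ and $\E[\Phi]=k$, so
\begin{equation}\label{eq:meanY}
\lambda\,\E[Y]=k\Big(1-\frac\lambda b\Big)\le\gamma k .
\end{equation}
By \eqref{eq:gnz}, $\E[|I|(|I|-1)]=\E[|I|\,\Phi]$. This says that $\Cov(|I|,\Phi)=\Var|I|-k$, and hence
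\begin{equation}\label{eq:varY}
(1+\lambda D)\Var|I|=k+\lambda\Cov(|I|,Y).
\end{equation}

Order the vertices. Then $(|I\cap N[v]|-1)_+$ counts the pairs $w<w'$ in $I\cap N[v]$ such that no vertex of $N[v]$ before $w$ lies in $I$. So $Y$ is a nonnegative combination of indicators of events $\mathcal B$, each of which requires at most two given vertices to be occupied and at most $D$ given vertices to be vacant.

Fix such a $\mathcal B$ of positive probability, and impose its requirements one at a time. At each stage the undetermined vertices carry a hardcore model on an induced subgraph. For any vertex $w$ of that subgraph, Lemma~\ref{lem:influence} gives
\[
\big|\E[|I|\mid X_w=1]-\E[|I|\mid X_w=0]\big|=\frac{|\Cov(X_w,|I|)|}{\Var[X_w]}\le\eta .
\]
Requiring $w$ to be occupied therefore changes the expected size by at most $\eta$. Requiring it to be vacant changes the expected size by at most $\E[X_w]\,\eta\le\lambda\eta$. Thus $\E[|I|\mid\mathcal B]-k\le(2+\lambda D)\eta\le18\eta$.

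Summing over the events gives $\Cov(|I|,Y)\le18\eta\,\E[Y]$. By \eqref{eq:meanY} and \eqref{eq:varY},
\[
\Var|I|\le k+18\eta\gamma k=2179k .\qquad\qed
\]

\subsection{Special graph classes (proof of Corollary~\ref{cor:classes})}
\begin{lemma}[\cite{CCC25,GJM26a}]\label{lem:bochner}
Suppose that all adjacency eigenvalues of $G$ are at least $-\ell$, where $\ell\ge1$, and that $(\ell-1)\lambda_v\le1-\gamma$ for all $v$, where $0<\gamma\le1$. Then the hardcore model satisfies $\gamma\Var[\sum_vc_vX_v]\le\sum_vc_v^2\,\E[X_v]$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ generate the process in which each free vertex $v$ is added at rate $\lambda_v$ and each occupied vertex is removed at rate $1$. Put $\partial_vf(I)=f(I+v)-f(I)$ if $v$ is free, and $\partial_vf(I)=0$ otherwise. Then
\[
\mathcal D(f,g):=-\E[f\,\mathcal Lg]=\sum_v\lambda_v\E[\partial_vf\,\partial_vg].
\]
Let $\mathcal L_v$ be the corresponding generator on $G-N[v]$. When $v$ is free,
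\[
\partial_v\mathcal Lf=\mathcal L_v\partial_vf-\partial_vf-\sum_{w\in N[v]}\lambda_w\partial_wf .
\]
Conditioned on $v$ being free, $I$ follows the hardcore model on $G-N[v]$, for which $\mathcal L_v$ is nonpositive. Writing $\xi_v=\lambda_v\partial_vf$ and $A_G$ for the adjacency matrix, we obtain
\[
\E[(\mathcal Lf)^2]=-\mathcal D(f,\mathcal Lf)\ge\mathcal D(f,f)+\E[\xi^{\top}(A_G+\mathrm{Id})\xi]\ge\gamma\,\mathcal D(f,f).
\]
So $-\mathcal L$ has spectral gap at least $\gamma$. Apply the Poincar\'e inequality to $f=\sum_vc_vX_v$.
\end{proof}

For part (1), take $\lambda=b(G,k)$ in Theorem~\ref{thm:transfer}. Its first hypothesis is \eqref{eq:occupancy}. Since $n-kD\ge k(\ell-1)+\delta n$ and $k(\ell-1)\le n$, we have $(\ell-1)b\le1/(1+\delta)$. Induced subgraphs inherit the eigenvalue bound. So Lemma~\ref{lem:bochner} with $\gamma=\delta/4$ gives the second hypothesis with $\eta=4/\delta$.

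For part (2), take $\lambda=(1-\delta/2)\e/D\le(1-\delta/2)\lambda_c$. Lemma~\ref{lem:influence} gives the second hypothesis with $\eta=484/\delta$. Davies, Jenssen, Perkins and Roberts \cite{DJPR18} proved that every triangle-free graph $H$ of maximum degree at most $\Delta$ satisfies
\[
\frac{\E|I|}{|V(H)|}\ge\frac\lambda{1+\lambda}\cdot\frac{W(\Delta\log(1+\lambda))}{\Delta\log(1+\lambda)},
\]
where $W$ is the Lambert function. As $\Delta\to\infty$, $D$ times the right side tends to $W((1-\delta/2)\e)$. This is at least $1-\delta/2$, because $W$ is concave with $W(0)=0$ and $W(\e)=1$. So the first hypothesis holds for $\Delta\ge\Delta_0(\delta)$. \qed

\subsection{Hard spheres (proof of Corollary~\ref{cor:spheres})}
Put $\omega=\operatorname{vol}(B_{2r})$, so that the hypothesis reads $k\omega(1+\beta_d)\le1-\delta$. For $q$ a power of two, let $G_q$ be the graph on the grid $q^{-1}\mathbb Z^d/\mathbb Z^d$ that joins distinct points at distance at most $2r$. It has $n=q^d$ vertices and is $\Delta$-regular, with $D=(\omega+o(1))n$ as $q\to\infty$.

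The eigenvalues of $(A_{G_q}+\mathrm{Id})/n$ are the Fourier sums
\[
s_q(\xi)=\frac1n\sum_{x\in B_{2r}\cap q^{-1}\mathbb Z^d}\cos(2\pi\langle\xi,x\rangle),\qquad\xi\in\mathbb Z^d,\quad\|\xi\|_\infty\le q/2 .
\]
The union of the grid cells centered at these points $x$ has Fourier coefficients $s_q(\xi)\prod_i\frac{\sin(\pi\xi_i/q)}{\pi\xi_i/q}$. They converge to the Fourier coefficients of $B_{2r}$, uniformly in $\xi$. The product lies in $[(2/\pi)^d,1]$ and tends to $1$ for fixed $\xi$, and the coefficients of $B_{2r}$ tend to $0$ as $|\xi|\to\infty$. Hence $\min_\xi s_q(\xi)\ge-\beta_d\omega-o(1)$.

For large $q$, Corollary~\ref{cor:classes}(1) therefore applies to $(G_q,k)$ with gap $\delta/2$. It gives a time $t=O_\delta(k\log(2k/\eps))$, independent of $q$, at which the Metropolis walk on $G_q$ is within $\eps$ of stationarity.

Fix the initial configuration. Drive the walk on $G_q$ by the proposals of the single-sphere chain, rounding all coordinates down to the grid. The two chains make the same decisions unless a proposal falls within $2\sqrt d/q$ of the boundary of an excluded ball. For fixed $t$ and $k$ this has probability $o(1)$. Similarly, rounding the continuum stationary law gives $\pi_{G_q,k}$ up to $o(1)$ in total variation.

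So the rounded law at time $t$ and the rounded stationary law are within $\eps+o(1)$ of each other. As $q\to\infty$, the grid partitions refine and generate the Borel sets. These distances therefore converge to the distance between the unrounded laws. \qed

\appendix
\section{Mixing Time from Entropy Contraction}\label{sec:mix}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
After a vertex is removed, at least $n/(1+B)$ vertices are free. So the Metropolis kernel is entrywise at least $1/(1+B)$ times the heat-bath kernel. It is therefore a mixture of the heat-bath kernel and another kernel that preserves $\pi$. By convexity of relative entropy, both walks contract entropy at rate $\rho=1/((1+B)\Lambda_0k)$.

Let $\nu=f\pi$ with $f>0$ and $\E_\pi[f]=1$. Inequality \eqref{eq:gibbs} gives $\E_\pi[(Pf)\log f]\le\KL{\nu P}\pi$. Hence
\[
\E_\pi[(f-Pf)\log f]\ge\KL\nu\pi-\KL{\nu P}\pi\ge\rho\,\Ent_\pi[f],
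\]
which is the MLS bound.

A point mass can have relative entropy of order $k\log n$, so we use a burn-in to remove the dependence on $n$. Label the $k$ particles. Say that a particle is \emph{placed} when it is selected in the heat-bath walk, or when its proposal is accepted in the Metropolis walk. In each step, whatever the past, a given particle is placed with probability at least $1/((1+B)k)$. It is placed at a given vertex with probability at most $(1+B)/(kn)$.

Let $t_0=\lceil(1+B)k\log(2k/\eps)\rceil$, and let $\mathcal G$ be the event that every particle has been placed by time $t_0$. Then $\mathcal G$ fails with probability at most $\eps/2$. A union bound over the labelings of $I$ and the times of the last placements gives
\[
\mathbf{Pr}[I_{t_0}=I\text{ and }\mathcal G]\le k!\Big(\frac{(1+B)t_0}{kn}\Big)^k\le\Big(\frac{(1+B)t_0}k\Big)^k\pi(I),
\]
where we used $\pi(I)\ge k!/n^k$. So the law $\nu$ of $I_{t_0}$ given $\mathcal G$ satisfies
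\[
\KL\nu\pi\le\log2+k\log\frac{(1+B)t_0}k=O_B\Big(\frac{k^2}\eps\Big).
\]
After $O_B(\rho^{-1}\log(2k/\eps))$ further steps this falls below $\eps^2/2$. By Pinsker's inequality, the conditioned chain is then within $\eps/2$ of $\pi$ in total variation, so the original chain is within $\eps$.
\end{proof}

\end{document}
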